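\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\title{Descriptive complexity of Borel Wang tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\bS}[1]{\mathbf{\Sigma}^0_{#1}}
\newcommand{\bP}[1]{\mathbf{\Pi}^0_{#1}}
\newcommand{\bD}[1]{\mathbf{\Delta}^0_{#1}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }
\newcommand{\pf}{\noindent{\bf Proof.}\ }
\newcommand{\eop}{\hfill$\square$\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}

\begin{document}
\maketitle

\noindent{\bf Abstract.} We show that finite sets of Wang tiles simulate all effectively closed uniformization problems, with control of the Borel class. Consequently, each infinite recursive ordinal is the least Borel rank of a solution of some tiling problem on the free part of $2^{\Z^2}$, the supremum of these ranks is $\delta^1_2$, and the existence of a Borel solution is a $\Sigma^1_2$-complete property. We also show that, for local problems on $\Z^2$, solvability in both measure and category does not imply Borel solvability, and solvability in category does not imply solvability in measure.

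\medskip
\noindent{\it Mathematics Subject Classification.} Primary: 03E15, Secondary: 37B51, 54H05

\noindent{\it Keywords and phrases.} Borel class, coloring, local problem, uniformization, Wang tile

\section{Introduction}

Suppose that a simply defined problem on a Polish space has a Borel solution. Does it have one of low Borel rank? Lecomte and Zelen\'y [L-Z2] gave a negative answer for decompositions into countably many rectangles, and for colorings. For each countable ordinal $\xi\geq1$, they built a relation which is a difference of two closed sets, has a Borel 2-coloring, and has no $\bD\xi$-measurable countable coloring. Closed examples followed in [L-Z3] (see [L-Z1] and [G-L-T-Z] for the related dichotomy problems). In these examples the complexity is built into the graph, which changes with $\xi$. Here we study the same question when the graph is a fixed grid and the problem is given by finitely many local rules.

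A {\bf Wang tile} is a unit square with colored sides. If $T$ is a finite set of tiles, then $S_T\subseteq T^{\Z^2}$ is the set of tilings in which adjacent sides have the same color. A {\bf solution} of $T$ on a $\Z^2$-space $X$ is an equivariant map from $X$ into $S_T$. Each subshift of finite type is effectively conjugate to some $S_T$, so this covers all locally checkable labeling problems on $\Z^2$. The standard test space is the free part $\F$ of the shift $2^{\Z^2}$. If $T$ has a Borel solution on $\F$, then the {\bf rank} of $T$ is the least $\xi$ for which it has a $\bS\xi$-measurable one.

In dimension one, a problem with a Borel solution has a continuous one. This fails in dimension two, for example for proper 3-colorings (see [G-J-K-S1] and [G-R]). Is there at least a finite bound on the rank, or a recursive one? There is not. Recall that $\delta^1_2$ is the supremum of the order types of the $\Delta^1_2$ well-orders on $\omega$.

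\begin{thm}
(a) For each recursive ordinal $\xi\geq1$, there is a finite set of tiles whose rank is between $\xi$ and $2+\xi$. In particular, each infinite recursive ordinal is a rank.

(b) The supremum of the ranks of the finite sets of tiles is $\delta^1_2$.
\end{thm}

The closest result that we know is due to Weilacher [W], who separated the finite Baire classes by local problems on non-abelian free groups.

Gao, Jackson, Krohne and Seward [G-J-K-S1] proved that the existence of a continuous solution on $\F$ is a $\Sigma^0_1$-complete property of $T$. For Borel solutions, $\Sigma^1_2$-completeness results are known when the Borel graph is part of the input (see [T-V] and [B-C-G-G-R-V]). We obtain one for a single action of $\Z^2$.

\begin{thm}
The set of finite sets of tiles having a Borel solution on $\F$ is $\Sigma^1_2$-complete.
\end{thm}

Greb\'\i k and Rozho\v n [G-R] began a systematic comparison of the notions of solvability on grids. Berlow, Bernshteyn, Lyons and Weilacher [B-B-L-W] found a local problem on $\Z^2$ which is solvable in measure but not in category. To our knowledge, it was open whether Baire measurable solvability implies Borel solvability, or measurable solvability. Both implications fail.

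\begin{thm}
(a) There is a finite set of tiles with no Borel solution on $\F$ which has, on each free Borel $\Z^2$-action on a Polish space, a solution which is universally measurable and Baire measurable.

(b) There is a finite set of tiles which has a Baire measurable solution on each free Borel $\Z^2$-action on a Polish space, but no solution on $\F$ measurable for the uniform product measure.
\end{thm}

These results come from one reduction. A {\bf uniformization} of $R\subseteq2^\omega\times\omega^\omega$ will be a total map $F:2^\omega\to\omega^\omega$ whose graph is contained in $R$. Let $\OO$ be the square of the group of 3-adic integers, on which $\Z^2$ acts freely by addition.

\begin{thm}
From an index of a $\Pi^0_1$ set $R\subseteq2^\omega\times\omega^\omega$, one can compute a finite set $T_R$ of tiles such that, for each $1\leq\xi<\omega_1$,

(a) if $T_R$ has a $\bS\xi$-measurable solution on $\F$ or on $\OO$, then $R$ has a $\bS\xi$-measurable uniformization,

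(b) if $R$ has a $\bS\xi$-measurable uniformization, then $T_R$ has a $\bS{2+\xi}$-measurable solution on each zero-dimensional Polish space with a free continuous action of $\Z^2$.
\end{thm}

In Section 2, we construct tiles that force a hierarchy of nets and run a computation on it. This adapts the fixed point tilings of Durand, Romashchenko and Shen [D-R-S], which go back to ideas of G\'acs. Their macro-tiles form periodic grids, which cannot be chosen in a Borel way on $\F$, so we replace the grids with arbitrary nets.

In Section 3, we attach to a hierarchy a real, its signal, which records at which scales the origin is close to the nets. The nets are chosen by the solution. The main point is that no Borel choice can suppress a signal: each real occurs, on a set which is large in a sense mixing measure and category. The fact that generic points come close to infinitely many marker sets goes back to [G-J-K-S2]. We use 2-colorings to forbid infinite delays, in the spirit of [B-B-L-W], and we compute Borel classes with Montgomery's theorem, as in [L-Z2].

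In Section 4, we prove the four theorems and give an application to 3-colorings of compact graphs.

\section{Hierarchies}

\head{Notation.} The elements of $\Z^2$ are called {\bf sites}. We write $\|\cdot\|$ for the maximum norm, $\dist$ for the associated distance, and $B(u,\rho)$ for the closed balls. Actions are written additively. The shift is $(y+g)(z):=y(z+g)$, so that $g$ acts on sets of sites by $V\mapsto V-g$. We set
$$L_n:=3^{4^n},\qquad\mbox{so that } L_{n+1}=L_n^4,$$
and we always assume that $n\geq2$. An {\bf $n$-net} is a set $V$ of sites, pairwise at distance $>L_n$, such that each site is within $L_n$ of $V$. For an integer $k\geq 1$, a ball of radius $kL_n$ contains at most $(2k)^2$ sites pairwise at distance $>L_n$. Finally, we define the cross
$$C_n:=\{(i,0),(0,i)\mid |i|\leq10L_{n+1}\}.$$

Let $V=(V_n)_{n\geq m}$, where $V_n$ is an $n$-net. The points of $V_n$ are the {\bf nodes of level $n$}. The {\bf parent} $\pi(u)$ of such a node $u$ is the point of $V_{n+1}$ nearest to $u$ for the Euclidean distance, ties being broken lexicographically. The {\bf ancestors} of a site $z$ are the point $z_m$ of $V_m$ nearest to $z$ in the same sense, and the nodes $z_{n+1}:=\pi(z_n)$. Note that
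$$\|z_n-z\|\leq\sqrt2\,(L_m+\dots+L_n)\leq2L_n.$$

\begin{defi}
(a) We say that $V$ is {\bf regular} if $\sup_n\dist(0,Z_n)/L_n^2=\infty$, where $Z_n:=V_{n+1}+C_n$.

(b) An {\bf $m$-hierarchy} is such a sequence $V$, together with a binary word $p_u$ of length $4n$, called a {\bf tag}, for each node $u$ of level $n$. It is regular if $V$ is.

(c) A {\bf rule} is a set $Q$ of tuples $(n,p,d,p')$, with $p,p'$ binary words of lengths $4n$, $4n+4$ and $d\in\Z^2$, which is decidable in time polynomial in $n+\log(2+\|d\|)$. A hierarchy {\bf obeys} $Q$ if $(n,p_u,\pi(u)-u,p_{\pi(u)})\in Q$ for each $n\geq m$ and each node $u$ of level $n$.
\end{defi}

Hierarchies carry the product topology. Regularity is a $\bP2$ property, and it is invariant under translations. It can always be achieved by moving the nets.

\begin{lem}
Let $W$ be an $(n+1)$-net. Then there is $s<1000$ such that
$$\dist\big(0,\,W+3sL_n^3(1,1)+C_n\big)>L_n^3.$$
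\end{lem}

\pf If $s$ fails, then there are $w\in W\cap B(0,11L_{n+1})$ and $i\in\{1,2\}$ with $|w_i+3sL_n^3|\leq L_n^3$. Each pair $(w,i)$ accounts for at most one $s$, and there are at most $2\cdot22^2<1000$ pairs.\eop

\begin{thm}
Let $Q$ be a rule. Then there are $m\geq2$, a subshift of finite type $S$, and

(a) a continuous equivariant map $D$ from $S$ into the set of $m$-hierarchies obeying $Q$,

(b) a continuous equivariant map $E$ from the set of regular $m$-hierarchies obeying $Q$ into $S$.

\noindent Moreover, $m$ and $S$ can be computed from a program and a polynomial time bound for $Q$.
\end{thm}

\pf Each node will carry a word. The nodes of level $n$ will store, a few symbols each, the words of the nodes of level $n+1$ and the computations that check these words.

\head{The machine.} Fix a deterministic Turing machine $U$, with one tape indexed by $\omega$, which is universal in the following sense. From any machine $M$, we can compute a binary word $e$ such that, on the inputs beginning with $e\#$, $U$ gives the same answers as $M$ with at most a polynomial slowdown. We arrange that $U$ accepts by returning to cell $0$ and staying there in a special state.

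Let $b$ be an input, padded with blanks to length $L$. The first $L$ configurations of $U$ on $b$ form an array $t\in\Gamma^{L\times L}$, where $\Gamma$ is a fixed finite alphabet and $t(i,j)$ describes cell $i$ at time $j$. This array is characterized by two families of equations. The {\it initial equations} give $t(i,0)$ in terms of $i$ and $b(i)$. The {\it transition equations} give $t(i,j+1)$ in terms of those of $t(i-1,j)$, $t(i,j)$, $t(i+1,j)$ that are defined. The {\it final equation} says that $t(0,L-1)$ shows the accepting state.

\head{Boards and records.} We set $\ell_n:=C4^n$, where the absolute constant $C$ is specified below. We only consider $n$ so large that $\ell_{n+1}<L_n$, and we write $L:=L_n$, $L':=L_{n+1}$. A {\it board} at a site $v$ consists of a tag $p_v$ of length $4n+4$, a binary word $a_v$ of length $\ell_{n+1}$, a word $b_v$ of length $L$ in the tape alphabet, and an array $t_v\in\Gamma^{L\times L}$. It is divided into {\it items}, each having a {\it support}:
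$$\begin{array}{ll}
p_v & B(v,10L'),\\
a_v(j) & v+\big([-10L',10L']\times\{jL\}\big),\\
b_v(i) & v+\big(\{iL\}\times[-10L',10L']\big),\\
t_v(i,j)\qquad & \{v+(iL,jL)\}.
\end{array}$$
A site $u$ {\it sees} an item if it is within $2L$ of its support. If $u$ sees some item of the board at $v$, then it sees $p_v$. It sees at most $35$ other items of this board, and $v-u$ determines which ones.

An {\it $n$-record} consists of a tag of length $4n$, a set of vectors $d\in B(0,10L'+2L)$ pairwise at distance $>L'$, and, for each such $d$, values for the items of a board at $d$ that are seen by $0$. When this record is placed at $u$, we say that $u$ {\it lists} the sites $u+d$ and {\it stores} the corresponding items. There are at most $22^2$ vectors $d$. So, if $C$ is large enough, $n$-records can be coded by binary words of length $\ell_n$ that begin with the tag, coding and decoding taking time polynomial in $4^n$.

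An {\it $n$-configuration} is an $n$-net $V$ with a binary word $a_u$ of length $\ell_n$ at each $u\in V$. Given a binary word $e$, the {\it view} from $u\in V$ is the word $e\#1^n\#$ followed by the list of the pairs $(u'-u,a_{u'})$, for $u'\in V\cap B(u,3L)$, in lexicographic order and in a fixed format. Its length is $O(|e|+4^n)$. Knowing only $e$, $n$ and $V\cap B(u,3L)$, we can tell, for each position of the view, either which symbol it holds or which bit $a_{u'}(j)$ it holds.

\head{The conditions.} We say that $u\in V$ is {\it valid} if the words in its view code $n$-records and the following conditions hold.

\begin{itemize}
\item[(1)] If $u$ lists $v$, and $u'\in V\cap B(u,3L)$ sees $p_v$, then $u'$ lists $v$. Moreover, $u$ and $u'$ give the same values to the items of the board at $v$ that they both see.

\item[(2)] Each site of $B(u,L)$ is within $L'$ of a site listed by $u$.

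\item[(3)] If $v$ is the listed site nearest to $u$, in the sense used for parents, and $p$ is the tag of the record of $u$, then $(n,p,v-u,p_v)\in Q$.

\item[(4)] Let $v$ be listed by $u$. Consider the equations $a_v(j)=p_v(j)$ for $j<4n+4$, and the initial, transition and final equations for $(b_v,t_v)$. Those which only involve items stored by $u$ hold.

\item[(5)] Let $v\in B(u,5L')$ be listed by $u$, and let $b_v(i)$ be stored by $u$. Consider position $i$ of the view from $v$, padded with blanks, in an $(n+1)$-configuration whose points in $B(v,3L')$ are the sites of this ball listed by $u$. If it holds a known symbol, then $b_v(i)$ is this symbol. If it holds a bit $a_{v'}(j)$ and $u$ stores the item $a_{v'}(j)$, then $b_v(i)=a_{v'}(j)$.
\end{itemize}

A configuration is valid if all its points are valid. Validity of $u$ depends only on the view from $u$, from which $e$ and $n$ can be read. It is decided by a machine $M$ in time polynomial in the length of the view. Indeed, the numbers involved have $O(4^n)$ digits, (2) asks whether boundedly many boxes cover a box, and the view considered in (5) has length $O(|e|+4^{n+1})$ before padding.

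From now on, $e$ is the word associated with this machine $M$. As $L_n=3^{4^n}$ grows faster than any polynomial in $4^n$, we can compute $m\geq 2$ such that, for $n\geq m$, the following are less than $L_n$: the number $\ell_{n+1}$, the length of each view in an $(n+1)$-configuration, and the running time of $U$ on such a view. Let $S$ be the set of valid $m$-configurations, with a blank symbol at the sites outside the net. This is a subshift of finite type.

\head{Decoding.} Let $n\geq m$, and let $(V,a)$ be a valid $n$-configuration. Join two points of $V$ if their distance is at most $3L$. Then the points of $V$ that see a given item form a nonempty connected set. To check this, choose for each site $z$ of the support a point $\nu(z)\in V$ within $L$ of $z$. The support is a box, adjacent sites give joined points, and any point of $V$ within $2L$ of $z$ is joined to $\nu(z)$.

Let $V'$ be the set of all listed sites. By (1) and connectedness, each $v\in V'$ is listed by all the points of $V$ that see $p_v$, and each item has a well-defined value. So there is a board at each $v\in V'$. Two points of $V'$ within $L'$ of each other are listed by a common point of $V$, and are therefore equal. With (2), this shows that $V'$ is an $(n+1)$-net. The parent of $u\in V$ is listed by $u$, so (3) is the instance of $Q$ at $u$.

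For each equation in (4), some point of $V$ sees all the items involved. For the transition equation giving $t_v(i,j+1)$, for instance, take a point within $L$ of $v+(iL,jL)$. Thus $a_v$ begins with $p_v$, and $t_v$ is an accepting computation on $b_v$.

Moreover, $b_v$ is the padded view from $v$ in the configuration $(V',(a_v)_{v\in V'})$. Indeed, a point of $V\cap B(v,5L')$ lists all of $V'\cap B(v,3L')$. If position $i$ holds a known symbol, apply (5) to a point of $V$ within $L$ of $v+(iL,0)$. If it holds $a_{v'}(j)$, apply (5) to a point of $V$ within $L$ of $(v_1+iL,v'_2+jL)$. This site lies in $B(v,4L')$ and in the supports of both $b_v(i)$ and $a_{v'}(j)$.

So $M$ accepts all these views, and $(V',(a_v)_{v\in V'})$ is a valid $(n+1)$-configuration. It is determined locally and equivariantly by $(V,a)$. Iterating, and keeping only the nets and the tags, we get $D$.

\head{Encoding.} Let $H$ be a regular $m$-hierarchy obeying $Q$, with nets $V_n$. Let $a=(a_v)_{v\in V_{n+1}}$ be any family of binary words of length $\ell_{n+1}$. We put a board at each $v\in V_{n+1}$: $p_v$ is the tag given by $H$, $a_v$ is the given word, $b_v$ is the padded view from $v$, and $t_v$ is the computation of $U$ on $b_v$. We give each $u\in V_n$ the code of the record made of its own tag and of all the items that it sees. Call the resulting family $E_n(a)$. The word $E_n(a)_u$ depends only on a finite part of $H$ and on the $a_v$ with $\|v-u\|\leq14L_{n+1}$. It does not depend on $a$ at all if $\dist(u,Z_n)>2L_n^2$, since $u$ then sees only tags.

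Let $u\in V_k$. By regularity, there is $n>k$ with $\dist(u,Z_n)>3L_n^2$. The word $\big(E_kE_{k+1}\cdots E_n(a)\big)_u$ depends on $a$ only through the words $E_n(a)_v$ with
$$\|v-u\|\leq14(L_{k+1}+\dots+L_n)\leq15L_n,$$
and these do not depend on $a$. So the limit
$$a^k:=\lim_{n\to\infty}E_kE_{k+1}\cdots E_n(\mbox{zero words})$$
exists pointwise, and $a^k=E_k(a^{k+1})$. Each $a^k_u$ is determined by a finite part of $H$, so $E(H):=(V_m,a^m)$ is continuous and equivariant in $H$.

It remains to see that each $(V_n,a^n)$ is valid. By construction, (1)--(5) hold everywhere, except possibly for the final equations. The final equation of the board at $v$ holds if $v$ is valid in $(V_{n+1},a^{n+1})$, by the choice of $m$. So if $u_n\in V_n$ is not valid, then some $u_{n+1}\in V_{n+1}$ with $\|u_{n+1}-u_n\|\leq2L_n^2$ is not valid. Repeating this, we get points $u_{j+1}\in V_{j+1}\subseteq Z_j$ with $\|u_{j+1}-u_n\|\leq3L_j^2$ for each $j\geq n$. This contradicts regularity.\eop

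\section{Signals}

\head{Notation.} Let $\col(n)$ be the exponent of $2$ in $n+1$, so that $\col$ takes each value infinitely often. Fix a sequence of nets. A node $u$ of level $n$ is {\bf central} if $\|\pi(u)-u\|\leq L_n^2$, and {\bf $k$-central} if moreover $\col(n)=k$. The {\bf chain} of $u$ is $u,\pi(u),\pi(\pi(u)),\dots$ The {\bf signal} $r_u\in2^\omega$ of $u$ is defined by
$$r_u(k)=1\iff\mbox{the chain of $u$ contains infinitely many $(k+1)$-central nodes.}$$
The signal of a site is the common signal of its ancestors. The sequence of nets is {\bf connected} if any two sites have a common ancestor.

A {\bf parity function} on an invariant set $B$ is a Borel map $\chi:B\to\Z/2\Z$ with $\chi(x+g)=\chi(x)+g_1+g_2$ for all $x\in B$ and $g\in\Z^2$.

\begin{lem}
If infinitely many ancestors of $0$ are central, then the sequence of nets is connected.
\end{lem}

\pf Let $u_n$ be the ancestor of $0$ of level $n$. If $u_n$ is central and $\|z\|\leq L_n$, then $\|z_n-u_{n+1}\|\leq L_n^2+5L_n<L_{n+1}/4$. So $z_{n+1}=u_{n+1}$.\eop

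\head{(A) The rule attached to a closed set}

\medskip
Let $R\subseteq2^\omega\times\omega^\omega$ be $\Pi^0_1$. For $w\in\omega^{\leq\omega}$, we set $\hat w:=0^{w(0)}10^{w(1)}1\cdots$. Fix a recursive enumeration of basic open sets $N_{\sigma_0}\times N_{w_0}$ whose union is the complement of $R$. Let $R^*$ be the set of pairs $(\sigma,\tau)$ of binary words, of the same length $n$, such that no pair $(\sigma_0,w_0)$ with $\sigma_0\subseteq\sigma$ and $\hat w_0\subseteq\tau$ is enumerated within $n$ steps. Then $R^*$ is decidable in polynomial time, and
$$(r,w)\in R\iff\forall n\ \ (r|n,\hat w|n)\in R^*.$$

We read the tag of a node $u$ of level $n$ as four binary words $(\sigma,\tau,f,c)$ of length $n$. The words $\sigma$ and $\tau$ will be initial segments of the signal and of some $\hat w$. The bit $f(k)=1$ promises that the chain of $u$ has no $k$-central node. The bits of $c$ prevent infinite delays. We say that $k<n$ is {\bf released} at $u$ in each of the following cases:

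\begin{itemize}
\item $k=0$ and $\tau(n-1)=1$,
\item $k\geq1$, $\sigma(k-1)=1$ and $u$ is $k$-central,
\item $k\geq1$, $\sigma(k-1)=0$ and $f(k)=1$.
\end{itemize}

Let $(\sigma',\tau',f',c')$ be the tag of $\pi(u)$, and $d:=\pi(u)-u$. The rule $Q_R$ requires that

\begin{itemize}
\item[(i)] $\sigma\subseteq\sigma'$, $\tau\subseteq\tau'$ and $(\sigma,\tau)\in R^*$,
\item[(ii)] if $k<n$ and $f(k)=1$, then $f'(k)=1$ and $u$ is not $k$-central,
\item[(iii)] if $k<n$ is not released at $u$, then $c(k)\equiv c'(k)+d_1+d_2\pmod2$.
\end{itemize}

These conditions depend only on $n$, $d$ and the two tags, and they define a rule, uniformly in an index of $R$. Given a sequence of nets and a node $u$, we define $f_u\in2^\omega$ by: $f_u(k)=1$ if and only if the chain of $u$ has no $k$-central node.

\begin{lem}
Let $V$ be a sequence of nets, and $F$ be a map such that $(r_u,F(r_u))\in R$ for each node $u$. Then there are tags that turn $V$ into a hierarchy obeying $Q_R$. They depend continuously and equivariantly on $V$ and the family of the triples $(r_u,F(r_u),f_u)$.
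\end{lem}

\pf For $u$ of level $n$, we set $\sigma:=r_u|n$, $\tau:=\widehat{F(r_u)}|n$ and $f:=f_u|n$. As $r_u=r_{\pi(u)}$, (i) and (ii) hold. Each $k<n$ is released at some node of the chain of $u$, by the definition of the signal and because $\widehat{F(r_u)}$ has infinitely many ones. Let $v$ be the first such node, and let $c(k)$ be the parity of the sum of the coordinates of $v-u$. If $k$ is not released at $u$, then $u$ and $\pi(u)$ give the same $v$, which proves (iii). The search for $v$ terminates, which gives continuity.\eop

Conversely, let $H$ be a hierarchy obeying $Q_R$. We define $\sigma_H,\tau_H\in2^\omega$ as the unions of the words $\sigma$ and $\tau$ of the ancestors of $0$. They depend continuously on $H$. We say that $H$ is {\bf sound} if it is connected and each $k$ is released at infinitely many ancestors of $0$. Soundness is a translation invariant Borel property, and $\sigma_H,\tau_H$ are invariant on the connected hierarchies.

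\begin{lem}
(a) If $H$ obeys $Q_R$ and is sound, then $\sigma_H$ is the signal of $0$, and $\tau_H=\hat w$ for some $w$ with $(\sigma_H,w)\in R$.

(b) The set of hierarchies that obey $Q_R$, are connected and are not sound has a parity function.
\end{lem}

\pf (a) As $0$ is released infinitely often, $\tau_H$ has infinitely many ones and is of the form $\hat w$. By (i), $(\sigma_H,w)\in R$. Let $k\geq1$. If $\sigma_H(k-1)=1$, then infinitely many ancestors of $0$ are $k$-central, since $k$ is released infinitely often. If $\sigma_H(k-1)=0$, then some ancestor has $f(k)=1$, and by (ii) only finitely many are $k$-central.

(b) Let $u_n$ be the ancestor of $0$ of level $n$, and $c_n$ be the last word of its tag. Let $k$ be least such that $k$ is released at only finitely many $u_n$. By (iii), the parity of $c_n(k)+(u_n)_1+(u_n)_2$ is eventually constant. Call it $\chi(H)$. By connectedness, translating $H$ by $g$ replaces $u_n$ with $u_n-g$ for large $n$, and changes neither $k$ nor these $c_n$. So $\chi$ is a parity function.\eop

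\head{(B) Small sets}

\medskip
Fix $m\geq2$. For $n\geq m$, we set $q_n:=9L_n$ and $I_n:=\{0,\dots,L_n^3-1\}^2$. Then $q_n$ is a power of $3$ and $q_{n+1}=L_n^3q_n$. Let $\mu$ be the uniform product measure on $\Omega:=\prod_{n\geq m}I_n$.

Let $P_n$ be the set of maps from $\prod_{j>n}I_j$ into $I_n$ that depend on finitely many coordinates. It is countable, and we give it the discrete topology. Then $P:=\prod_{n\geq m}P_n$ is a Polish space.

Let $r\in2^\omega$. We say that $k\in\omega$ is {\bf $r$-steered} if $k=0$, or $k\geq 1$ and $r(k-1)=1$. For $\varphi\in P$ and $\alpha\in\Omega$, we set
$$\delta_n:=\left\{\begin{array}{ll}\varphi_n\big((\alpha_j)_{j>n}\big)&\mbox{if $\col(n)$ is $r$-steered,}\\ \alpha_n&\mbox{otherwise,}\end{array}\right.
\qquad\Phi(r,\varphi,\alpha):=\sum_{n\geq m}q_n\delta_n\in\OO.$$
The map $\Phi$ is continuous. Changing finitely many coordinates of $\varphi$ or $\alpha$ changes finitely many digits $\delta_n$, so it does not change the orbit of $\Phi(r,\varphi,\alpha)$.

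\begin{defi}
A Borel set $B\subseteq\OO$ is {\bf $r$-small} if $\mu\big(\{\alpha\mid\Phi(r,\varphi,\alpha)\in B\}\big)=0$ for comeager many $\varphi\in P$.
\end{defi}

The $r$-small sets form a $\sigma$-ideal of Borel sets that does not contain $\OO$.

\begin{lem}
Let $B$ be a Borel subset of $\OO$.

(a) If $B$ is invariant, then $B$ or its complement is $r$-small.

(b) If $B$ is invariant and has a parity function, then $B$ is $r$-small.

(c) If $B\in\bS\xi$, then $\{r\in2^\omega\mid B\mbox{ is not $r$-small}\}\in\bS\xi$.
\end{lem}

\pf (a) By Kolmogorov's zero-one law, the measure in Definition 3.4 is $0$ or $1$ for each $\varphi$. It is a Borel function of $\varphi$, unaffected by changing finitely many coordinates. It remains to apply the topological zero-one law (see 8.47 in [K]).

(b) Let $B_0,B_1$ be the two level sets of the parity function. Let $h_\varepsilon(\varphi)\in L^1(\mu)$ be the characteristic function of $\{\alpha\mid\Phi(r,\varphi,\alpha)\in B_\varepsilon\}$. The map $h_0$ is Borel, so its restriction to some comeager set $G$ is continuous. Shrinking $G$, we may assume that it is closed under changes of finitely many coordinates.

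Let $\varphi\in G$. If $\col(n)=0$, let $\varphi^n$ be obtained from $\varphi$ by replacing $\varphi_n$ with $\theta\circ\varphi_n$, where $\theta:I_n\to I_n$ changes the first coordinate by $\pm1$ and keeps the second one. Only the digit $\delta_n$ is affected, so
$$\Phi(r,\varphi^n,\alpha)-\Phi(r,\varphi,\alpha)=(\pm q_n,0).$$
As $q_n$ is odd, $h_0(\varphi^n)=h_1(\varphi)$. As $\varphi^n$ tends to $\varphi$ in $G$, we get $h_0(\varphi)=h_1(\varphi)$. These are characteristic functions of disjoint sets, so both vanish almost everywhere.

(c) The set of pairs $(r,\varphi)$ with $\mu\big(\{\alpha\mid\Phi(r,\varphi,\alpha)\in B\}\big)>0$ is $\bS\xi$ (see 22.25 in [K]). By Montgomery's theorem (see 22.22 in [K]), so is the set of $r$ at which its section is non-meager.\eop

The next lemma is the heart of the lower bounds. Note that the ideal does not depend on the nets.

\begin{lem}
Let $x\mapsto(V_n(x))_{n\geq m}$ be a Borel equivariant map from $\OO$ into the sequences of nets, and let $r\in2^\omega$. Then, for all $x$ outside an $r$-small set, the sequence $(V_n(x))_{n\geq m}$ is connected and the signal of $0$ is $r$.
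\end{lem}

\pf Write $x=\Phi(r,\varphi,\alpha)$, and let $A_n$ be the set of $x$ for which the ancestor of $0$ of level $n$ is central. By Lemma 3.1, it is enough to prove the following, for each $k$, comeager many $\varphi$ and almost all $\alpha$: there are infinitely many $n$ with $\col(n)=k$ and $x\in A_n$ if and only if $k$ is $r$-steered.

Fix $n$, and write $x=y+h$, with
$$y:=\sum_{j>n}q_j\delta_j,\qquad h\in q_n\delta_n+[0,q_n)^2\subseteq[0,q_{n+1})^2.$$
The point $y$ depends only on $(\varphi_j)_{j>n}$ and $(\alpha_j)_{j>n}$. By equivariance, $x\in A_n$ if and only if the ancestor $h_n$ of the site $h$ is central for the nets of $y$. Recall that $\|h_n-h\|\leq2L_n$.

\medskip
Assume first that $k$ is not $r$-steered, and that $\col(n)=k$. If $x\in A_n$, then $h$ is within $2L_n^2$ of $V_{n+1}(y)$. At most $144$ points of $V_{n+1}(y)$ are within $2L_n^2$ of $[0,q_{n+1})^2$. A ball of radius $2L_n^2$ meets at most $L_n^2$ of the $L_n^6$ boxes $q_n\delta+[0,q_n)^2$, where $\delta\in I_n$. For each fixed $\varphi$, the digit $\delta_n=\alpha_n$ is uniformly distributed and independent of $y$. So $x\in A_n$ with probability at most $144L_n^{-4}$, and the Borel--Cantelli lemma applies.

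\medskip
Assume now that $k$ is $r$-steered, and that $\col(n)=k$. As $q_{n+1}=9L_{n+1}$, the net $V_{n+1}(y)$ meets $[0,q_{n+1})^2$. Let $v$ be its lexicographically first point there, and let $\gamma_n(y)\in I_n$ be such that $v\in q_n\gamma_n(y)+[0,q_n)^2$. The map $\gamma_n$ is Borel. If $\delta_n=\gamma_n(y)$, then $\|h_n-v\|\leq11L_n$, so $x\in A_n$.

For $N\geq 1$, let $G_N$ be the Borel set of $\varphi\in P$ for which there is $n\geq N$ with $\col(n)=k$ and
$$\mu\Big(\big\{\alpha\mid\varphi_n\big((\alpha_j)_{j>n}\big)\neq\gamma_n(y)\big\}\Big)<2^{-N}.\eqno{(*)}$$
We claim that $G_N$ is comeager. Let $O$ be a nonempty basic open subset of $P$. Choose $n\geq N$ with $\col(n)=k$ such that $O$ only restricts coordinates below $n$. For fixed $(\varphi_j)_{j>n}$, $\gamma_n(y)$ is a measurable function of $(\alpha_j)_{j>n}$, so $(*)$ holds for some choice of $\varphi_n\in P_n$. As $P_n$ is countable, one choice works for a non-meager set of sequences $(\varphi_j)_{j>n}$. As $P_n$ is discrete, and $(*)$ does not involve the coordinates of $\varphi$ below $n$, the set $G_N\cap O$ is non-meager. This proves the claim.

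Let $\varphi\in\bigcap_NG_N$, and choose $n_N\geq N$ witnessing that $\varphi\in G_N$. By the Borel--Cantelli lemma, almost surely $x\in A_{n_N}$ for all large $N$.\eop

\section{Negative results}

\head{(A) The reduction}

\head{Proof of Theorem 1.4.} We apply Theorem 2.3 to $Q_R$, which gives $m$, $S$, $D$ and $E$. Let $T_R$ be a set of tiles with $S_{T_R}$ conjugate to $S$. We identify these two subshifts.

\medskip
(a) We first pass from $\F$ to $\OO$. For $x\in\OO\setminus\{0\}$, let $\nu(x)$ be the largest $j$ with $x\in3^j\OO$, and set $\nu(0):=0$. Define $\iota:\OO\to2^{\Z^2}$ by $\iota(x)(g):=\nu(x+g)\bmod2$. This map is Borel, equivariant, and continuous off the orbit $\Z^2$ of $0$. It takes values in $\F$. Indeed, given $x\in\OO$ and $h\in\Z^2\setminus\{0\}$, the density of $\Z^2$ gives $g$ with $\nu(x+g)=\nu(h)+1$, and then $\nu(x+g+h)=\nu(h)$.

So in both cases we have a Borel equivariant map $c:\OO\to S$ whose restriction to $\OO\setminus\Z^2$ is $\bS\xi$-measurable. We set $H(x):=D(c(x))$, and we let $Y$ be the invariant Borel set of the $x\notin\Z^2$ for which $H(x)$ is sound.

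Let $r\in2^\omega$. The orbit $\Z^2$ has a parity function. So $\OO\setminus Y$ is $r$-small, by Lemmas 3.6, 3.3.(b) and 3.5.(b). The map $x\mapsto\tau_{H(x)}$ is invariant on $Y$. By Lemma 3.5.(a), applied to each coordinate, there is $\tau(r)\in2^\omega$ such that $\tau_{H(x)}=\tau(r)$ outside an $r$-small set. By Lemma 3.6, we can find $x\in Y$ such that $\tau_{H(x)}=\tau(r)$ and the signal of $0$ is $r$. Lemma 3.3.(a) then gives $F(r)\in\omega^\omega$ with $\tau(r)=\widehat{F(r)}$ and $(r,F(r))\in R$.

Let $O\subseteq2^\omega$ be open. There is a $\bS\xi$ subset $B$ of $\OO$ that agrees with $\{x\mid\tau_{H(x)}\in O\}$ off $\Z^2$. Then $\tau(r)\in O$ if and only if $B$ is not $r$-small. By Lemma 3.5.(c), $r\mapsto\tau(r)$ is $\bS\xi$-measurable. So is $F$, since $\hat w\mapsto w$ is continuous.

\medskip
(b) Let $X$ be the given space and $F$ be the uniformization. For $n\geq m$, join $x$ to $x+g$ whenever $0<\|g\|\leq L_n$. This graph has a clopen maximal independent set $M_n$. To see this, cover $X$ with clopen independent sets $O_0,O_1,\dots$, and add at step $i$ the points of $O_i$ with no neighbor already chosen. The resulting set is open, and its complement is the open set of its neighbors. Then $W_n(x):=\{g\mid x+g\in M_n\}$ is an $n$-net. For $s<1000$, we set
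$$V^s_m(x):=W_m(x),\qquad V^s_{n+1}(x):=W_{n+1}(x)+3sL_n^3(1,1).$$
Each map $V^s$ is continuous and equivariant. By Lemma 2.2 and the pigeonhole principle, some $V^s(x)$ is regular. Let $V(x)$ be the first regular one. The map $V$ is equivariant.

For $s<1000$, $u\in\Z^2$, $n\geq m$ and $k\in\omega$, each of the following conditions on $x$ is $\bP2$:

\begin{itemize}
\item $V^s(x)$ is regular,
\item $u$ is a node of level $n$ of $V^s(x)$, and $r_u(k)=1$,
\item $u$ is a node of level $n$ of $V^s(x)$, and $f_u(k)=1$.
\end{itemize}

We add these sets and their complements to the topology of $X$. The new open sets are $\bS3$ for the old topology. By induction, the new $\bS\xi$ sets are $\bS{2+\xi}$ for the old topology. In the new topology, $V(x)$, $r_u$ and $f_u$ depend continuously on $x$, and $F(r_u)$ is a $\bS\xi$-measurable function of $x$. So Lemma 3.2 gives an equivariant map $H$ into the regular hierarchies obeying $Q_R$ which is $\bS\xi$-measurable for the new topology. The required solution is $E\circ H$.\eop

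\head{(B) Ranks and complexity}

\medskip
We need two facts about uniformizations. The first one is standard.

\begin{lem}
Let $\xi\geq1$ be a recursive ordinal. Then there is a map $F:2^\omega\to\omega^\omega$ with a $\Pi^0_1$ graph which is $\bS\xi$-measurable, and not $\bS\eta$-measurable for any $\eta<\xi$.
\end{lem}

\pf Take a recursive Borel code for a $\bS\xi$ set $B\subseteq 2^\omega$ which is not $\bP\xi$. This is a recursive well-founded tree of sets $B_s$ with $B_\emptyset=B$. The set $B_s$ is clopen if $s$ is a leaf, $B_s=\bigcup_i\neg B_{si}$ otherwise, and $B_s\in\bD\xi$ if $s\neq\emptyset$. We index the coordinates of $F(r)$ by the nodes $s\neq\emptyset$. We set $F(r)(s):=0$ if $r\notin B_s$. If $r\in B_s$, then $F(r)(s):=1$ at a leaf, and $F(r)(s):=1+\min\{i\mid r\notin B_{si}\}$ elsewhere.

The value at an inner node is characterized by a $\Pi^0_1$ condition on the values at its children. As the tree is well-founded, the graph of $F$ is $\Pi^0_1$. The map $F$ is $\bS\xi$-measurable, and $B$ is the preimage of an open set.\eop

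The $\mathbf\Sigma^1_2$-completeness of the existence of a Borel uniformization is known (see [A-K]). We need an effective version with a bound on the class.

\begin{lem}
From an index of a $\Sigma^1_1$ set $A$ of linear orders on $\omega$, one can compute a $\Pi^0_1$ set $R_A\subseteq2^\omega\times\omega^\omega$ such that

(a) if $A$ contains a well-order, then $R_A$ has a Borel uniformization,

(b) if $R_A$ has a $\bS\xi$-measurable uniformization, then $A$ contains a well-order of type at most $\xi+4$,

(c) if $A$ is the set of all ill-founded linear orders, then each vertical section of $R_A$ is nonempty.
\end{lem}

\pf A {\it jump sequence} over $r$ along a linear order $\prec$ is a sequence $(J_k)_{k\in\omega}$ of subsets of $\omega$ such that $J_k$ is the Turing jump of $r\oplus\{\langle j,i\rangle\mid j\prec k\wedge i\in J_j\}$. This is a $\Pi^0_2$ condition. We put $(r,w)$ in $R_A$ if $w$ codes an order $\prec$, a witness for the $\Sigma^1_1$ statement that $\prec$ is in $A$, a jump sequence over $r$ along $\prec$, and a Skolem function for this $\Pi^0_2$ condition.

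(a) Fix a well-order in $A$ and a witness. The jump sequence and the least Skolem function are Borel functions of $r$.

(b) Let $F$ be the uniformization. Choose $r$ such that $\xi<\omega_1^r$ and the sets $\{r'\mid F(r')(i)=j\}$ are uniformly $\Sigma^0_\xi(r)$. Then $F(r)\leq_Tr^{(\xi+1)}$. Let $\prec$ and $(J_k)$ be coded by $F(r)$. Let $|k|$ be the order type of the set of predecessors of $k$ if this set is well-ordered, and $\infty$ otherwise. Note that $J_j'\leq_TJ_k$ if $j\prec k$. We prove by induction on $\beta<\omega_1^r$ that
$$|k|\geq\beta+2\ \Rightarrow\ r^{(\beta)}\leq_TJ_k.$$
The cases of $0$ and of successors are immediate. If $\beta$ is a limit, choose $i\prec j\prec k$ with $|i|\geq\beta$. Then $J_i$ computes each $r^{(\gamma)}$ with $\gamma<\beta$. By the theorem of Enderton and Putnam [E-P], relativized to $r$, this implies that $r^{(\beta)}\leq_TJ_i''$. And $J_i''\leq_TJ_k$.

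No $J_k$ computes $r^{(\xi+2)}$. So $|k|<\xi+4$ for each $k$, and $\prec$ is a well-order of type at most $\xi+4$.

(c) The set of linear orders carrying a jump sequence over $r$ is analytic and contains all the well-orders. So it contains an ill-founded order.\eop

\head{Proof of Theorem 1.2.} The existence of a Borel code for a solution is a $\Sigma^1_2$ property. Conversely, let $K\subseteq\omega$ be $\Sigma^1_2$. There is a recursive assignment of linear orders $\prec_{i,z}$ on $\omega$ to the pairs $(i,z)\in\omega\times\omega^\omega$ such that $i\in K$ if and only if some $\prec_{i,z}$ is a well-order. Let $A_i:=\{\prec_{i,z}\ \mid z\in\omega^\omega\}$. By Lemma 4.2 and Theorem 1.4, $i\in K$ if and only if $T_{R_{A_i}}$ has a Borel solution on $\F$.\eop

\head{Proof of Theorem 1.1.} (a) Apply Theorem 1.4 to the graph of the map given by Lemma 4.1.

(b) The Borel codes for solutions of a given $T$ form a $\Pi^1_1$ set. If this set is nonempty, then it has a $\Delta^1_2$ element (see Section 4E in [Mo]). So each rank is less than $\delta^1_2$.

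Conversely, let $\xi<\delta^1_2$, and let $y_0$ be a $\Delta^1_2$ well-order on $\omega$ of type at least $\xi+5$. The set $\{y_0\}$ is $\Sigma^1_2$. So there is a recursive assignment of linear orders $\prec_{y,z}$ such that $y=y_0$ if and only if some $\prec_{y,z}$ is a well-order. Let $A$ be the $\Sigma^1_1$ set of the ordered sums of $y$ and $\prec_{y,z}$, where $y$ ranges over the linear orders on $\omega$ and $z\in\omega^\omega$. Then $A$ contains a well-order, and each well-order in $A$ has type at least $\xi+5$. By Lemma 4.2 and Theorem 1.4, $T_{R_A}$ has Borel solutions on $\F$ and on $\OO$, and none of them is $\bS\xi$-measurable.\eop

\head{(C) Measure and category}

\head{Proof of Theorem 1.3.} Each Borel action of $\Z^2$ on a Polish space is continuous for some zero-dimensional Polish topology with the same Borel sets. So the nets $W_n(x)$ from the proof of Theorem 1.4.(b) are available, as Borel functions of $x$, for each free Borel action.

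\medskip
(a) Let $A$ be the set of all ill-founded linear orders, and $R:=R_A$. By Lemma 4.2.(b) and Theorem 1.4.(a), $T_R$ has no Borel solution on $\F$. By Lemma 4.2.(c) and the Jankov--von Neumann theorem (see 18.1 in [K]), $R$ has a $\sigma(\mathbf\Sigma^1_1)$-measurable uniformization $F$. The proof of Theorem 1.4.(b), applied to this $F$, gives a $\sigma(\mathbf\Sigma^1_1)$-measurable solution. Such a map is universally measurable and Baire measurable.

\medskip
(b) Let $R:=\{(r,w)\mid r(0)=1\}$, and let $X$ be a nonempty Polish space with a free Borel action. For $g=(g_n)_{n\geq m}$ in the Polish space $\prod_{n\geq m}\Z^2$, we set $V^g_n(x):=W_n(x)+g_n$. Say that $(x,g)$ is {\it good} if $V^g(x)$ is regular and each node $u$ satisfies $r_u(0)=1$.

Fix $x$ and $g_m,\dots,g_n$. We can choose $g_{n+1}$ so that a given node of level $n$ is central. By Lemma 2.2, we can also choose it so that $\dist(0,Z_n)>L_n^3$. Hence, for each $x$, the pair $(x,g)$ is good for comeager many $g$. By the Kuratowski--Ulam theorem, there is $g$ such that the invariant Borel set $\{x\mid(x,g)\mbox{ is good}\}$ is comeager. On this set, Lemma 3.2 with $F$ constant, followed by $E$, gives a Borel solution. We extend it to the other orbits using the axiom of choice.

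Now let $\lambda$ be the uniform product measure on $\F$, and suppose that there is a $\lambda$-measurable solution $c$. It is Borel on an invariant conull Borel set. Let $H(x):=D(c(x))$, with nets $V_n$. By invariance, a given site belongs to $V_{n+1}$ with probability at most $L_{n+1}^{-2}$. So $0$ is within $2L_n^2$ of $V_{n+1}$ with probability at most $25L_n^{-4}$. Thus, almost surely, only finitely many ancestors of $0$ are central, and the signal of $0$ is zero.

Next, $H(x)$ is almost surely connected. Let $N_n$ be the set of sites $z$ such that the Euclidean bisector of two points of $V_{n+1}\cap B(z,2L_{n+1})$ meets the square $z+[-3L_n,3L_n]^2$. A box of side $L_{n+1}$ involves boundedly many bisectors, so it contains $O(L_nL_{n+1})$ points of $N_n$. By invariance, $0\in N_n$ with probability $O(L_n/L_{n+1})$. So almost surely $0\notin N_n$ for all large $n$. If $0\notin N_n$, then all the sites of $B(0,L_n)$ have the same ancestor of level $n+1$. Indeed, their ancestors of level $n$ lie in $B(0,3L_n)$, and if two of these had different parents, then the segment between them would meet the bisector of the parents.

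Finally, an invariant Borel set with a parity function is $\lambda$-null. Its two level sets have the same measure and are invariant under $(2\Z)^2$, which acts ergodically. By Lemma 3.3.(b), $H(x)$ is almost surely sound. By Lemma 3.3.(a), the signal $r$ of $0$ almost surely satisfies $r(0)=1$, which is absurd.\eop

\head{(D) Colorings}

\medskip
We return to the colorings considered in [L-Z2] and [L-Z3]. Below $\delta^1_2$, unbounded ranks already occur for 3-colorings of compact periodic graphs of bounded degree.

\begin{cor}
Let $1\leq\xi<\delta^1_2$. Then there are a finite set $W$ and a closed graph on $\OO\times W$, whose edges are the pairs $\{(x,w),(x+g,w')\}$ for $(w,w',g)$ in a fixed finite set, which has Borel chromatic number three and no $\bD\xi$-measurable 3-coloring.
\end{cor}

\pf The proof of Theorem 1.1.(b) gives a set $T$ of tiles with a Borel solution on $\OO$ and no $\bS\xi$-measurable one. Let $W:=3^T$. We join $(x,w)$ to $(x,w')$ if $w(t)\neq w'(t)$ for each $t\in T$. Let $\mathrm{east}(t)$ and $\mathrm{west}(t)$ be the colors of the corresponding sides of $t$. Whenever $\psi,\psi'$ are maps from the set of side colors into $3$ that differ at each point, we join $(x,\psi\circ\mathrm{east})$ to $(x+(1,0),\psi'\circ\mathrm{west})$. We do the same in the vertical direction.

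If a solution puts the tile $t_x$ at the origin for $x$, then $(x,w)\mapsto w(t_x)$ is a 3-coloring. The graph contains triangles, so its Borel chromatic number is three.

Conversely, by a theorem of Greenwell and Lov\'asz [G-L], each 3-coloring of $\{x\}\times W$ is of the form $w\mapsto\rho_x(w(t_x))$, for a unique tile $t_x$ and a unique permutation $\rho_x$ of $3$. Taking $\psi,\psi'$ constant, we see that $\rho_x=\rho_{x+(1,0)}$ for any 3-coloring of the whole graph. If $a:=\mathrm{east}(t_x)$ and $b:=\mathrm{west}(t_{x+(1,0)})$ were different, then we could choose $\psi,\psi'$ with $\psi(a)=\psi'(b)$, and get a monochromatic edge. The vertical direction is similar. So a $\bD\xi$-measurable 3-coloring would give a $\bS\xi$-measurable solution of $T$.\eop

\head{Remarks.} (1) Theorems 1.1 and 1.2 also hold for subshifts of finite type over $\Z^d$, for each $d\geq2$. We impose the tiling rule on each coset of $\Z^2$. The upper bounds follow from Theorem 1.4.(b), by restricting the action to $\Z^2$. The lower bounds hold because extension by zeros is a continuous $\Z^2$-equivariant map from $\F$ into the free part of $2^{\Z^d}$.

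\medskip
\noindent(2) Theorem 1.1 shows that the hierarchy does not collapse at any finite level, but it only locates the finite ranks up to an error of two. This leaves the following question.

\head{Question.} Is each positive integer the rank of a finite set of Wang tiles?

\section{References}

\begin{description}\setlength{\itemsep}{0pt}
\item[{[A-K]}] S. Adams and A. S. Kechris, Linear algebraic groups and countable Borel equivalence relations, {\it J. Amer. Math. Soc.} 13 (2000), 909--943
\item[{[B-B-L-W]}] K. Berlow, A. Bernshteyn, C. Lyons and F. Weilacher, Separating complexity classes of LCL problems on grids, preprint, 2025
\item[{[B-C-G-G-R-V]}] S. Brandt, Y.-J. Chang, J. Greb\'\i k, C. Grunau, V. Rozho\v n and Z. Vidny\'anszky, On homomorphism graphs, {\it Forum Math. Pi} 12 (2024)
\item[{[D-R-S]}] B. Durand, A. Romashchenko and A. Shen, Fixed-point tile sets and their applications, {\it J. Comput. System Sci.} 78 (2012), 731--764
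\item[{[E-P]}] H. B. Enderton and H. Putnam, A note on the hyperarithmetical hierarchy, {\it J. Symbolic Logic} 35 (1970), 429--430
\item[{[G-J-K-S1]}] S. Gao, S. Jackson, E. Krohne and B. Seward, Continuous combinatorics of abelian group actions, arXiv:1803.03872
\item[{[G-J-K-S2]}] S. Gao, S. Jackson, E. Krohne and B. Seward, Forcing constructions and countable Borel equivalence relations, {\it J. Symb. Log.} 87 (2022)
\item[{[G-L]}] D. Greenwell and L. Lov\'asz, Applications of product colouring, {\it Acta Math. Acad. Sci. Hungar.} 25 (1974), 335--340
\item[{[G-L-T-Z]}] N. Greenberg, D. Lecomte, D. Turetsky and M. Zelen\'y, Topology, forcing, and graph colourings, arXiv:2604.05554
\item[{[G-R]}] J. Greb\'\i k and V. Rozho\v n, Local problems on grids from the perspective of distributed algorithms, finitary factors, and descriptive combinatorics, {\it Adv. Math.} 431 (2023)
\item[{[K]}] A. S. Kechris, {\it Classical Descriptive Set Theory}, Springer-Verlag, 1995
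\item[{[L-Z1]}] D. Lecomte and M. Zelen\'y, Baire-class $\xi$ colorings: the first three levels, arXiv:1104.4860
\item[{[L-Z2]}] D. Lecomte and M. Zelen\'y, Descriptive complexity of countable unions of Borel rectangles, arXiv:1308.4540
\item[{[L-Z3]}] D. Lecomte and M. Zelen\'y, Borel chromatic number of closed graphs, arXiv:1406.7544
\item[{[Mo]}] Y. N. Moschovakis, {\it Descriptive Set Theory}, second edition, Amer. Math. Soc., 2009
\item[{[T-V]}] S. Todor\v cevi\'c and Z. Vidny\'anszky, A complexity problem for Borel graphs, arXiv:1710.05079
\item[{[W]}] F. Weilacher, LCLs in the Borel hierarchy, preprint
\end{description}

\end{document}
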